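\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}{Theorem}[subsubsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\on}{\operatorname}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\bA}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cg}{\check{\mathfrak g}}
\newcommand{\Bun}{\on{Bun}_G}
\newcommand{\coeff}{\on{coeff}}
\newcommand{\Frob}{\on{Frob}}

\begin{document}

\begin{abstract}
Let $G$ be a split semisimple group over a global function field of good
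characteristic. We prove that a discrete Arthur parameter for $G$, with
arbitrary ramification, belongs to a square-integrable automorphic
representation as soon as one central $L$-value attached to it is non-zero.
The condition is empty when the Arthur $SL_2$ is even, so for even parameters
this settles the existence assertion in Arthur's conjecture.

The representation is a residue of an Eisenstein series. We obtain its cuspidal
support from a Hecke eigensheaf in characteristic zero, by showing that
Whittaker coefficients of eigensheaves survive when the curve becomes singular.
\end{abstract}

\title{Automorphic realization of Arthur parameters over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Arthur parameters}

\subsubsection{} Arthur \cite{Art} conjectured that the discrete automorphic
spectrum of a reductive group is organized by parameters which combine a Galois
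representation with a commuting $SL_2$. Over function fields, there are now
methods that lead from cusp forms to parameters. This paper goes in the other
direction: we start with a parameter and construct an automorphic
representation.

\subsubsection{} Let $X$ be a smooth projective geometrically connected curve
over a finite field $\Fq$ of characteristic $p$, with function field $F$ and
ad\`eles $\bA$. Fix $\ell\neq p$ and an isomorphism $\Ql\simeq\mathbb C$. Let
$G$ be a split reductive group with dual group $\check G$. By a
\emph{parameter} we mean a continuous, almost everywhere unramified
homomorphism $\sigma:\on{Gal}_F\to\check G(\Ql)$. It is \emph{irreducible} if
its image lies in no proper parabolic subgroup.

Suppose $G$ is semisimple. A \emph{discrete Arthur parameter} is a pair
$\psi=(\sigma,\iota)$, where $\sigma$ is a parameter whose image has reductive
Zariski closure, $\iota:SL_2\to\check G$ is a homomorphism commuting with
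$\sigma$, and the common centralizer of $\sigma$ and $\iota$ is finite. The
diagonal torus of $SL_2$ defines a grading $\cg=\bigoplus_i\cg_i$, and
$\on{Gal}_F$ acts on each $\cg_i$ through $\sigma$. We call $\psi$ \emph{even}
if $\cg_1=0$.

\subsubsection{} Throughout, we assume that $p$ is good for $G$. This is no
condition in type $A$. It means $p>2$ in types $B,C,D$, it means $p>3$ in types
$G_2,F_4,E_6,E_7$, and it means $p>5$ in type $E_8$.

\begin{thm}\label{t:main}
Let $G$ be split semisimple, and let $\psi=(\sigma,\iota)$ be a discrete Arthur
parameter with $L(\frac12,\cg_1)\neq0$. Then $L^2(G(F)\backslash G(\bA))$ has
an irreducible subrepresentation whose Satake parameter at almost every place
$v$ is the semisimple part of
\[
\sigma(\Frob_v)\cdot\iota\big(\on{diag}(q_v^{1/2},q_v^{-1/2})\big).
\]
\end{thm}

\begin{cor}
Every even discrete Arthur parameter is realized in the discrete spectrum.
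\end{cor}

\noindent For example, the centralizer in $E_8$ of the $SL_2$ of type $D_4$ is
$F_4$, and this $SL_2$ is even. So every Zariski dense $F_4$-valued parameter
gives a square-integrable automorphic representation of $E_8$.

\begin{rem}
Arthur's multiplicity formula predicts a root number obstruction when
$\cg_1\ne0$, and our hypothesis is stronger than the absence of that
obstruction. We prove nothing when $L(\frac12,\cg_1)=0$. We also do not compute
multiplicities, and we do not treat non-split groups.
\end{rem}

\subsection{The cuspidal support}

\subsubsection{} To write down an Eisenstein series for $\psi$, one needs a
cusp form on a Levi subgroup with parameter $\sigma$. For a general group, we
must construct it.

\begin{thm}\label{t:cusp}
Let $G$ be split reductive and let $\sigma$ be an irreducible parameter. There
is a globally generic cuspidal representation of $G(\bA)$ whose Satake
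parameter is $\sigma(\Frob_v)^{\on{ss}}$ for almost all $v$.
\end{thm}

\subsection{Overview of the proof}

\subsubsection{} A sufficiently ramified cover of $X$ makes the local monodromy
of $\sigma$ unipotent. We glue two such covers into a nodal curve $C_1$ over
$\Fq(\!(t)\!)$ with two properties. First, $C_1$ can be smoothed to
characteristic zero, where $\sigma$ becomes unramified. Second, $C_1$
degenerates at $t=0$ to a Gorenstein curve that has $X$ as a component.

In characteristic zero, geometric Langlands gives an eigensheaf with
one-dimensional Whittaker coefficient. We specialize it twice. The coefficient
stays one-dimensional, because on eigensheaves it can be computed with either
$*$-pullback or $!$-pullback. So the trace of Frobenius on it is non-zero, and
Theorem \ref{t:cusp} follows.

\subsubsection{} For Theorem \ref{t:main}, let $\check H$ be the connected
centralizer of $\sigma$, and let $\check H_0$ be the centralizer in $\check H$
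of the diagonal torus of $SL_2$. We clear the poles of the Eisenstein series
and reduce its Taylor expansion to the cohomology ring of the flag variety of
$\check H_0$. All the terms that would violate square-integrability become
zero. On the other hand, a Whittaker coefficient of one constant term becomes
the class of a point.

\subsection{Relation to other work}

\subsubsection{} For $GL_n$, our results are due to Drinfeld and L.~Lafforgue
\cite{LL} and M\oe glin--Waldspurger \cite{MW1}. For general $G$, the closest
result is that of Gaitsgory--Lafforgue--Raskin \cite{GLR}. They describe the
everywhere unramified automorphic functions in terms of Arthur parameters, with
multiplicities and with no hypothesis on $L$-values. Their method uses the
unramified geometric Langlands equivalence in characteristic $p$, and it does
not allow ramification. Parameters have been attached to ramified cusp forms in
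\cite{VL} and \cite{OA1}.

Earlier results toward Theorem \ref{t:cusp} for ramified $\sigma$ include
\cite{OA2} and \cite{OA3}. These construct eigensheaves for Zariski dense
$\sigma$ with tame regular unipotent monodromy at one point, and, for $SL_n$,
Frobenius structures on them after an extension of constants. Potential
automorphy of Zariski dense unramified parameters is proved in \cite{BHKT}.

\subsubsection{} Several of the ideas below come from elsewhere. Specializing
automorphic sheaves from characteristic zero is the method of Gaitsgory--Raskin
\cite{GR2}, who use smooth curves. Proposition \ref{p:van} is a relative form
of the argument for nilpotent singular support in \cite{AGK}. The microlocal
nature of the Whittaker coefficient was found in \cite{FR} and \cite{NT}.
Degenerating a ramified cover to a split one goes back at least to de Jong
\cite{dJ}.

Residues of unramified Borel Eisenstein series are studied in \cite{Mil},
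\cite{DHO}, \cite{KO} and \cite{Heg}, and the use of equivariant cohomology to
control them is due to Kazhdan--Okounkov \cite{KO}. Temperedness at ramified
places, which we need in Proposition \ref{p:temp}, is proved for adjoint
exceptional groups in \cite{OA4}.

\subsection{Structure of the paper}
Section \ref{s:not} fixes notation. Section \ref{s:spec} proves the
specialization theorem, Section \ref{s:cusp} proves Theorem \ref{t:cusp}, and
Section \ref{s:res} proves Theorem \ref{t:main}.

\subsection{Conventions}
Sheaves have coefficients in $\Ql$, and all functors are derived. A complex on
a stack is constructible if it is bounded constructible on every chart of
finite type. We write $K\approx K'$ if $K$ is isomorphic to a shift and Tate
twist of $K'$. Changing the conventions for Hecke operators composes $\sigma$
with the Chevalley involution, which does not affect our statements.

\section{Basic notation}\label{s:not}

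Until \S\ref{ss:fun}, the center of $G$ is a torus. We fix a pinning
$T\subset B\supset N$, with $r$ simple roots $\alpha_i$, and a cocharacter
$\check\rho$ with $\langle\alpha_i,\check\rho\rangle=1$ for all $i$.

\subsection{Sheaves over a valuation ring}

\subsubsection{}\label{s:base} A \emph{base} is a scheme $S=\on{Spec}V$, where
$V$ is an algebraically closed field or a rank one valuation ring with
algebraically closed fraction field. All residue characteristics are $0$ or
$p$. We write $\jmath$ for the inclusion of a generic fiber.

By \cite[Thm.~4.1]{HS}, the functor $\jmath_*$ is an equivalence from
constructible complexes on the generic fiber of a finitely presented $S$-scheme
to complexes that are universally locally acyclic (ULA) over $S$. Every
constructible complex is built from one of these and one supported on the
special fiber. Hence $f_*$ and $f^!$ preserve constructibility.

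\subsubsection{}\label{s:braden} We use Braden's theorem over a base
\cite{Ric}. Let $\Gm$ act on a quasi-affine $S$-scheme $Z$, with fixed locus
$Z^0$, attractor $Z^+$ and repeller $Z^-$. For an equivariant complex $K$,
\[
(Z^0\to Z^+)^!(Z^+\to Z)^*K\simeq(Z^0\to Z^-)^*(Z^-\to Z)^!K.
\]
By the contraction principle, the two outer functors can be replaced by
$(Z^+\to Z^0)_!$ and $(Z^-\to Z^0)_*$.

\subsubsection{} Put $\mathsf H=\Ql\oplus\Ql(-1)[-1]$. Let $g$ be a function on
$Z$, let $i$ be the inclusion of its zero locus, and let $j$ be the inclusion
of the complement. The unit and the Kummer class of $g$ define
\[
\delta_g(K)=\on{Cone}\big(i^*K\otimes\mathsf H\to i^*j_*j^*K\big).
\]
This commutes with proper pushforward, smooth pullback and tensoring with lisse
sheaves. By relative purity, it vanishes if $K$ is pulled back along a smooth
map $Z\to Z'$ and $\{g=0\}$ is a divisor that is smooth over $Z'$.

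\begin{lem}\label{l:TS}
Let $\tilde g=g+\sum_{k=1}^n u_ky_k$ on $Z\times\mathbf A^{2n}$. Then
$\delta_{\tilde g}(K)$ is supported on $\{u=y=0\}$, and there
$\delta_{\tilde g}(K)\approx\delta_g(K)$.
\end{lem}

\begin{proof}
The first claim is relative purity. Let $\Gm$ act with weight $1$ on $u$ and
weight $-1$ on $y$. It preserves $\tilde g$. One form of the functor in
\S\ref{s:braden} commutes with $i^*$, and the other commutes with $j_*$. That
functor sends $K$ to $K(-n)[-2n]$, and it fixes complexes supported on
$\{u=y=0\}$.
\end{proof}

\subsection{Hecke eigensheaves}

\subsubsection{} A flat projective curve $C/S$ is \emph{admissible} if its
geometric fibers are connected, reduced and Gorenstein, and its dualizing sheaf
$\omega$ is ample. The stack $\Bun$ of $G$-bundles on $C$ is smooth over $S$.

Let $U$ be a fiberwise dense open subset of the smooth locus of $C$, and let
$\sigma$ be a $\check G$-local system on $U$. A finite family $(V_i)_{i\in I}$
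of representations of $\check G$ defines a Hecke functor $H_{(V_i)}$. It takes
values in complexes on $\Bun\times U^{(I)}$, where $U^{(I)}\subset U^I$ is the
locus of distinct points. An \emph{eigensheaf} for $\sigma$ is a constructible
complex $\cF$ on $\Bun$ with isomorphisms
\[
H_{(V_i)}(\cF)\simeq\cF\boxtimes(\boxtimes_i\,\sigma_{V_i})
\]
that are compatible with bijections of $I$.

\subsubsection{} Let $\varphi$ be an automorphism of $S$ that acts on
$\mathbb Z_\ell(1)$ by $q$, and suppose $(C,U,\sigma)$ is
$\varphi$-equivariant. The Satake sheaves are $\varphi$-equivariant. We
normalize these structures by powers of $q^{1/2}$ in the usual way
(cf.~\cite[\S1]{VL}), so that they respect the Satake equivalence and give the
Satake basis over $\Fq$. A \emph{$\varphi$-structure} on an eigensheaf is an
isomorphism $\varphi^*\cF\simeq\cF$ compatible with the isomorphisms above.

When $S=\on{Spec}\overline{\mathbb F}_q$ and $\varphi$ is Frobenius, the trace
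function of $\cF$ is a Hecke eigenfunction at every closed point of $U$, with
eigenvalue given by $\sigma$. For a point of degree $d$, one uses
$I=\mathbb Z/d$ and the cyclic permutation.

\subsection{The Whittaker coefficient}

\subsubsection{} Let $b_0\in\Bun(S)$ be induced from the $T$-bundle
$\check\rho(\omega)$. A subscript $\omega$ denotes the twist by this
$T$-bundle. The tangent space at $b_0$ is $E=H^1(C,\fg_\omega)$. Since
$H^1(\omega^k)=0$ for $k\ge2$, we have
\[
E=E_+\oplus E_-,\qquad E_+=H^1(\omega)^r=\mathbf A^r,
\]
where $\check\rho$ acts with weight $1$ on $E_+$ and with weights $\le0$ on
$E_-$. Let $\xi_0\in E^\vee$ be the sum of the coordinates on $E_+$.

\subsubsection{} We fix a chart at $b_0$. Choose a union $D$ of sections of $U$
that meets every component of every fiber. Choose a smooth affine $S$-scheme
$\mathcal P$ with a section $0$ and a family of $T$-bundles deforming
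$\check\rho(\omega)$, with bijective Kodaira--Spencer map. After shrinking
$\mathcal P$, the family is constant on the formal neighborhood of $D$, and
there are \'etale coordinates $\mathcal P\to H^1(\mathcal O)\otimes\mathfrak t$
that vanish only at $0$.

For each root $\alpha$, lift a basis of $H^1(\omega^{\on{ht}\alpha})$ to the
punctured neighborhood of $D$. Regluing along $D$ by a product of root elements
gives a $T$-invariant map
\[
\mathcal P\times\textstyle\prod_\alpha H^1(\omega^{\on{ht}\alpha})\to\Bun.
\]
Let $\cM$ be its smooth locus. It contains $0$, and hence it contains $E_+$,
which $\check\rho$ contracts to $0$. We have a $T$-equivariant \'etale map
$\epsilon:\cM\to E$ with $\epsilon^{-1}(0)=0$.

\subsubsection{} For a complex $K$ on $E_+$, consider the complex on $S$
\[
\Phi(K)=\on{Fib}\big(R\Gamma(E_+/S,K)\to R\Gamma(\{\xi_0=1\}/S,K)\big).
\]
Let $\coeff^*(\cF)$ and $\coeff^!(\cF)$ be the values of $\Phi$ on the
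$*$-pullback and the $!$-pullback of $\cF$ along $E_+\to\Bun$.

\begin{lem}\label{l:coeff}
The functor $\coeff^!$ commutes with $\jmath_*$, and $\coeff^*$ commutes with
restriction to the points of $S$. Over $\Fq$, let $\cF$ be a Weil complex with
trace function $f$, and let $\theta$ be a non-trivial character of $\Fq$. Then
\[
\on{Tr}(\Frob,\coeff^*(\cF))=\sum_{e\in E_+(\Fq)}f(e)\,\theta(\xi_0(e)).
\]
\end{lem}

\begin{proof}
The hyperplane $\{\xi_0=1\}$ is transversal to the $T$-orbits. So on
equivariant complexes its $*$-restriction and $!$-restriction agree up to shift
and twist, which gives the first claim.

The map $T\to\Gm^r$ is a split surjection. So a $T$-equivariant complex on
$E_+$ is a successive extension of complexes that live on a coordinate subspace
and are pulled back from $S$. For a non-zero subspace, both $\Phi$ and the sum
vanish. For the zero subspace, the claims are clear.
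\end{proof}

\subsection{Coadjoint linear algebra}

\subsubsection{} Let $\chi\in\fg^*$ be equal to $1$ on the simple root vectors
and to $0$ on the other root spaces and on $\mathfrak t$. An element of $\fg^*$
is \emph{nilpotent} if it kills a Borel subalgebra.

\begin{lem}\label{l:kostant}
\emph{(a)} Let $a$ be a geometric point of $\chi+\fn^\perp$. The parabolic
subgroups whose nilradical is killed by $a$ are finite in number, and one of
them is a Borel subgroup.

\emph{(b)} The orbit map $N\to\chi+\fn^\perp$ of $\chi$ is a closed immersion,
and its image is the set of nilpotent elements.
\end{lem}

\begin{proof}
Consider the pairs $(B',a)$, where $B'$ is a Borel subgroup and $a\in\fg^*$
kills its nilradical. This space is proper over $\fg^*$ and has the same
dimension. If $a\in\chi+\fn^\perp$, the Bruhat decomposition shows that $B'$ is
opposite to $B$. So over $\chi+\fn^\perp$ the projection is
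\[
N\times\mathfrak t^*\to\chi+\fn^\perp,\qquad(n,s)\mapsto n\cdot(\chi+s).
\]
This map is proper and affine, so it is finite. By dimension, the projection to
$\fg^*$ is then surjective, and this holds for every reductive group. Applying
it to Levi quotients, each parabolic in (a) contains one of the finitely many
Borel subgroups in (a). This proves (a).

The nilpotent elements form the image of $N\times\{0\}$. The stabilizer of
$\chi$ in $N$ is finite and normalized by $\check\rho$, so it has one geometric
point. It remains to show that $\chi([u,-])=0$ forces $u=0$ for $u\in\fn$, and
we can treat each height separately. In height one, this holds because the
simple roots are linearly independent modulo $p$.

In height $k\ge2$, the invariant form reduces the claim to the surjectivity of
$\on{ad}(f)$ from height $1-k$ to height $-k$, for a principal nilpotent $f$ of
height $-1$. In good characteristic, that is Springer's theorem \cite[\S2]{Spr}.
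\end{proof}

\subsubsection{}\label{s:Xi} By Serre duality,
$E^\vee=H^0(C,\fg^*_\omega\otimes\omega)$. The affine subspace
$\Xi=\xi_0+E_-^\vee$ consists of the sections that locally take values in
$\chi+\fn^\perp$. The group $\cN=\Gamma(C,N_\omega)\subset\on{Aut}(b_0)$ is an
affine space over $S$, and it acts on $\Xi$. By Lemma \ref{l:kostant}, the
orbit map $\cN\to\Xi$ of $\xi_0$ is a closed immersion. The fibers of $C$ are
reduced, so a geometric point of $\Xi\setminus\cN\xi_0$ is non-nilpotent at
some point of $U$.

\begin{lem}\label{l:mod}
Let $k$ be algebraically closed, and let $A\in\fg^*[\![z]\!]dz$ have a
non-nilpotent constant term $a\in\chi+\fn^\perp$. After conjugating $A$ by
$G(k[\![z]\!])$, there is a cocharacter $\lambda$ such that $a(d\lambda)\ne0$
and $z^\lambda$ is an isolated point of
\[
\{y\in\on{Gr}^\lambda:\ \on{Res}A(\on{Ad}_y\fg[\![z]\!])=0\}.
\]
\end{lem}

\begin{proof}
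Conjugate $a$ so that it kills $\fn$. Then $s=a|_{\mathfrak t}$ is non-zero.
Let $R_s$ be the set of roots with $s(d\check\alpha)=0$. Conjugating by $N$,
one height at a time, we arrange that $a$ also kills $\fg_\alpha$ for
$\alpha\notin R_s$.

Choose $\lambda$ with $s(d\lambda)\neq0$ that is shortest in its coset modulo
the coroots of $R_s$. Then $|\langle\alpha,\lambda\rangle|\le1$ on $R_s$. Using
the Weyl group of $R_s$, make $\lambda$ antidominant for $R_s$. Write $\fg(j)$
for the weight spaces of $\lambda$. Now $a$ kills $\fg(j)$ for $j<0$. For
$j\ge2$, the pairing $a([-,-])$ between $\fg(j)$ and $\fg(-j)$ is perfect.
Indeed, it is triangular with respect to height, and its diagonal entries are
$s(d\check\alpha)\ne0$.

The orbit $\on{Gr}^\lambda$ is an affine bundle over a partial flag variety. By
Lemma \ref{l:kostant}(a), our locus has finite image in that flag variety. The
fiber through $z^\lambda$ has coordinates $v_{m,j}\in z^m\fg(j)$ for
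$1\le m<j$. Its equations say that, after conjugation by the corresponding root
elements, the coefficient of $z^m$ in $A$ kills $\fg(-j)$.

The coordinate $v_{m,j}$ does not change the coefficients below $z^m$. It
changes the coefficient of $z^m$ on $\fg(-i)$ by $\pm a([v_{m,j},-])$, which is
zero for $i>j$. So the equations have a unique solution, found by taking $m$
increasing and then $j$ decreasing. A last conjugation moves this solution to
$z^\lambda$.
\end{proof}

\section{Specialization of Hecke eigensheaves}\label{s:spec}

In this section, $C/S$ is admissible and $\sigma$ is a $\check G$-local system
on $U$.

\subsection{A vanishing result}

\subsubsection{} The following is the only place in this section where the
Hecke property is essential.

\begin{prop}\label{p:van}
Let $\cF$ be an eigensheaf, let $W\to\Bun$ be a smooth map from a scheme, and
let $g$ be a function on $W$. Let $o$ be a geometric point of $\{g=0\}$ over
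$b_0$. Suppose that the relative differential $dg(o)$ is the pullback of some
$A\in\Xi\setminus\cN\xi_0$. Then $\delta_g(\cF)$ vanishes near $o$.
\end{prop}

\begin{proof}
\emph{Step 1.} Choose $x_0\in U$ at which $A$ is not nilpotent, and apply Lemma
\ref{l:mod} there. Let $W'$ classify triples $(w,x,b')$, where $w\in W$,
$x\in U$, and $b'$ is a modification of type $\lambda$ at $x$ of the bundle
$b(w)$. Let $o'=(o,x_0,z^\lambda)$.

The map $b':W'\to\Bun$ is smooth. If we move $x$ while keeping $b'$ fixed, then
$b(w)$ moves by the class of $\pm d\lambda/z$. This class pairs with $A$ to
$\pm a(d\lambda)\neq0$. So $\{g=0\}$ is smooth over $\Bun$ near $o'$, and
$\delta_g(\cF(b')\otimes\sigma_V(x))=0$ near $o'$ for every $V$.

Let $\pi:W''\to W'$ be the proper map that classifies a further modification
$b''$ of $b'$ at $x$, bounded by $-\lambda$. Let $K=\cF(b'')\otimes\on{IC}$.
The Hecke property says $\pi_*K\simeq\cF(b')\otimes\sigma_V(x)$ for the
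appropriate $V$. Hence
\begin{equation}\label{eq:push}
\pi_*\delta_g(K)=0\quad\text{near }o'.
\end{equation}

\emph{Step 2.} The condition $b''=b(w)$ defines a section $W'\subset W''$. It
lies in the open Schubert cell, where $K\approx\cF(b'')$. We now work
\'etale-locally near $o'\in W''$. Let $u_1,\dots,u_n$ be equations for the
section, with $n=\dim\on{Gr}^\lambda$. By smoothness, $b''$ lifts to a map
$\beta:W''\to W$ that equals $w$ on the section. Then
\[
g=g\circ\beta+\textstyle\sum_k u_ky_k
\]
for some functions $y_k$. Consider
\[
\gamma=(\beta,x,u,y):W''\to W\times U\times\mathbf A^{2n}.
\]

At a point $(o,x_0,b')$ of the section, the $y_k$ are, up to sign, the values
of $A$ on the infinitesimal motions of $b''$. They vanish exactly when $b'$
lies in the locus of Lemma \ref{l:mod}. So $\gamma$ is quasi-finite at $o'$.
Its source and target are smooth over $S$ of the same dimension. We may
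therefore assume that $\gamma$ is finite and flat.

\emph{Step 3.} Let $\delta_0=\delta_{g+\sum u_ky_k}(\cF)$ on the target of
$\gamma$. The trace map shows that $\delta_0$ is a direct summand of
$\gamma_*\delta_g(K)$, up to shift and twist. By Lemma \ref{l:TS}, it is
supported on $\{u=y=0\}$. Let $i$ be the inclusion of
$Z=\gamma^{-1}\{u=y=0\}$. Then the identity of $\delta_0$ factors through the
image under $\gamma_*$ of the natural map
\[
i^!\delta_g(K)\to i^*\delta_g(K).
\]
Since $Z$ lies in the section, $\pi$ embeds it as a closed subscheme of an
\'etale neighborhood of $o'$ in $W'$. The displayed map therefore factors
through $\pi_*\delta_g(K)$, and it is zero by \eqref{eq:push}. So $\delta_0=0$,
and Lemma \ref{l:TS} finishes the proof.
\end{proof}

\subsection{Comparing the two Whittaker coefficients}

\subsubsection{} It is important that the next statement holds over $S$, and
not only on its fibers.

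\begin{prop}\label{p:dual}
For an eigensheaf $\cF$, we have
$\coeff^*(\cF)\otimes\mathsf H\approx\coeff^!(\cF)\otimes\mathsf H$.
\end{prop}

\begin{proof}
\emph{Step 1.} Consider the deformation of $\cM$ to its tangent space,
\[
\widetilde\cM=\{(e,c,m)\in E\times\mathbf A^1\times\cM:\ \epsilon(m)=ce\}.
\]
Let $i:E\to\widetilde\cM$ be the locus $c=0$, and let $j$ be its complement.
Pull back $\cF$ along $m$, and put
\[
\nu=i^*j_*j^*\cF\simeq i^!j_!j^*\cF[1].
\]
This complex is equivariant for $T$ and for scaling on $E$.

The construction commutes with smooth maps of pointed charts and with smooth
base change. Over the base $\cN$, twist the marking of $\cM$ by the universal
automorphism of $b_0$, and compare the two charts through their fiber product
over $\Bun$. This shows that the pullbacks of $\nu$ along the action map and
the projection $\cN\times E\to E$ are isomorphic.

\emph{Step 2.} Let $a:E_+\to E$ be the inclusion. We claim that
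\begin{equation}\label{eq:res}
\Phi(a^*\nu)\simeq\coeff^*(\cF)\otimes\mathsf H,\qquad
\Phi(a^!\nu)\approx\coeff^!(\cF)\otimes\mathsf H.
\end{equation}
Let $t\in\Gm$ send $(e,c,m)$ to
$(t^{-1}\check\rho(t)e,\,tc,\,\check\rho(t)m)$. The fixed locus is $E_+$, the
repeller is $E$, and the attractor is $E_+\times\mathbf A^1$.

We have $i^!j_*=0$. By Braden's theorem, the $*$-restriction of $j_*j^*\cF$ to
the attractor has zero $!$-restriction to $c=0$. So it is the $*$-extension of
its restriction to $E_+\times\Gm$. There $m=ce=\check\rho(c)e$, so that
restriction is $\cF|_{E_+}\boxtimes\Ql$. Thus the natural map
$\cF|_{E_+}\otimes\mathsf H\to a^*\nu$ is an isomorphism. The second formula is
proved in the same way, using $i^*j_!=0$ and the inverse action.

\emph{Step 3.} Let $Y$ be a smooth $S$-scheme with a map to $E^\vee$. Let
$\cQ_Y\subset Y\times E$ be the locus $\langle\xi,e\rangle=1$, and put
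\[
\widehat\nu_Y=\on{Fib}\big(R\Gamma(Y\times E/Y,\nu)\to R\Gamma(\cQ_Y/Y,\nu)\big).
\]
The map $\cQ_Y\to E/\Gm$ is smooth. So the $*$-pullback and the $!$-pullback of
$\nu$ to $\cQ_Y$ agree up to shift and twist. Consequently, $\widehat\nu_Y$
commutes with $!$-pullback in $Y$, up to shift and twist. We claim that
\begin{equation}\label{eq:four}
\widehat\nu_{\{\xi_0\}}\simeq\Phi(a^*\nu),\qquad
R\Gamma(\Xi/S,\widehat\nu_\Xi)\simeq\Phi(a^!\nu).
\end{equation}

The first formula is the contraction principle for $E\to E_+$. For the second,
let $b$ be the inclusion of $E^\circ=E\setminus E_+$, and use the triangle
$a_*a^!\nu\to\nu\to b_*b^*\nu$. Its first term contributes $\Phi(a^!\nu)$,
because $\Xi$ is an affine space. Its last term contributes zero by smooth base
change, because $\Xi\times E$ and $\cQ_\Xi$ are both affine bundles over
$E^\circ$.

\emph{Step 4.} Let $g(m,\xi)=\langle\xi,\epsilon(m)\rangle$ on $\cM\times Y$,
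where $Y=E^\vee\setminus0$. We claim that
\begin{equation}\label{eq:micro}
\widehat\nu_Y[1]\simeq\delta_g(\cF)|_{0\times Y}.
\end{equation}
By contraction and Step 2, $R\Gamma(Y\times E/Y,\nu)$ is
$\cF|_0\otimes\mathsf H$, where the second summand of $\mathsf H$ comes from
the Kummer class of $c$.

Let $\mathcal B$ be the blow-up of $\cM$ at $0$. The strict transform of
$\{g=0\}$ in $\mathcal B\times Y$ is a divisor that is smooth over
$\mathcal B$. Its complement is the locus $\langle\xi,e\rangle=1$ in
$\widetilde\cM\times Y$. On this complement we have $c=g$, and the exceptional
divisor is $\cQ_Y$. For complexes pulled back from $\mathcal B$, relative
purity shows that $*$-extension across the strict transform commutes with
restriction to the exceptional divisor.

By proper base change along $\mathcal B\to\cM$, it follows that
$R\Gamma(\cQ_Y/Y,\nu)$ is the restriction to $0\times Y$ of the $*$-extension
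of $\cF$ from $\{g\ne0\}$. Since $c=g$, the map to it from
$\cF|_0\otimes\mathsf H$ is the one that defines $\delta_g$. This proves
\eqref{eq:micro}.

\emph{Step 5.} We have $dg(0,\xi)=\xi$. By \eqref{eq:micro} and Proposition
\ref{p:van}, $\widehat\nu_\Xi$ is supported on the orbit $\cN\xi_0\simeq\cN$.
By Step 1, it is pulled back from $S$ on that orbit. The orbit is an affine
space, so the cohomology of $\widehat\nu_\Xi$ and its $!$-fiber at $\xi_0$
agree up to shift and twist. Now combine \eqref{eq:four} and \eqref{eq:res}.
\end{proof}

\subsection{The specialization theorem}

\subsubsection{} An eigensheaf over a field is \emph{normalized} if
$\coeff^*(\cF)$ has total dimension one. By Proposition \ref{p:dual}, it is
equivalent to ask this of $\coeff^!(\cF)$.

\begin{thm}\label{t:spec}
Let $S$ be the spectrum of a valuation ring as in \S\ref{s:base}, and let
$(C,U,\sigma)$ be $\varphi$-equivariant. If the generic fiber has a normalized
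eigensheaf with a $\varphi$-structure, then so does the special fiber.
\end{thm}

\begin{proof}
Let $\cF_\eta$ be the given eigensheaf, and let $\cF=\jmath_*\cF_\eta$. Hecke
functors preserve the ULA property, because they use a ULA kernel and a proper
pushforward. By \S\ref{s:base}, the Hecke isomorphisms and the
$\varphi$-structure extend uniquely to $\cF$. They then restrict to the special
fiber.

By Lemma \ref{l:coeff}, we have $\coeff^!(\cF)=\jmath_*\coeff^!(\cF_\eta)$.
This complex is constant on $S$, because the fraction field is algebraically
closed. By Proposition \ref{p:dual}, $\coeff^*(\cF)$ is constant as well. It
commutes with restriction to both fibers, so the special fiber of $\cF$ is
normalized.
\end{proof}

\section{Existence of cusp forms}\label{s:cusp}

\subsection{Characteristic zero}

\subsubsection{} We use geometric Langlands through the following statement.

\begin{thm}[Gaitsgory--Raskin]\label{t:GR}
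Let $C$ be a smooth projective curve of genus at least two over an
algebraically closed field of characteristic zero, and let $\sigma$ be an
irreducible $\check G$-local system on $C$. Then $\sigma$ has a normalized
eigensheaf. If $(C,\sigma)$ is $\varphi$-equivariant, this eigensheaf has a
$\varphi$-structure.
\end{thm}

Let us explain how to extract this from the literature. By \cite[\S2]{GR2},
there is an equivalence
\[
\on{Shv}_{\on{Nilp}}(\Bun)\simeq
\on{IndCoh}_{\on{Nilp}}(\on{LS}^{\on{restr}}_{\check G}).
\]
It is linear over $\on{QCoh}(\on{LS}^{\on{restr}}_{\check G})$, and it turns
the vacuum Whittaker coefficient into global sections \cite[\S1.2]{GR2}. Hence
that coefficient is an equivalence from the category of Hecke eigensheaves for
$\sigma$, with all their coherences, to $\on{Vect}$. Let $\cF$ correspond to
$\Ql$. It is constructible by \cite[\S5]{GR1} and the comparison with the Betti
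theory in \cite[\S2]{GR2}.

The stack of $N_\omega$-torsors is a unipotent gerbe over $E_+$. So the vacuum
coefficient is $\coeff^!$, up to a shift and a translation by a torsor under
the center of $G$. Such a translation is a Hecke functor, so it changes $\cF$
only by a line. Finally, $\varphi^*\cF$ is an eigensheaf for $\sigma$ whose
coefficient is one-dimensional and in the same degree. It is therefore
isomorphic to $\cF$ as an eigensheaf.

\subsection{A degenerating cover}

\subsubsection{}\label{s:local} Let $\sigma$ be an irreducible parameter, with
image $\Gamma$. Choose a finite set $\Sigma$ of places that contains the
ramified ones and three further places $x_0,x_1,x_2$, where $x_1$ and $x_2$
have coprime degrees.

The group $\Gamma$ has an open normal pro-$\ell$ subgroup. So for each
$x\in\Sigma$, there is a totally ramified separable extension
$k(x)(\!(u_x)\!)$ of $F_x$ over which inertia has pro-$\ell$ image. Enlarging
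these extensions, we may assume that they all have the same degree $d\ge2$. Let
$\mathsf P_x$ be the Eisenstein polynomial of $u_x$. Using the $\ell$-power
roots of $u_x$, the restriction of $\sigma$ to the extension factors through a
homomorphism
\[
\sigma_x:\mathbb Z_\ell(1)\rtimes\on{Gal}_{k(x)}\to\Gamma.
\]

The closure of $q_x^{\mathbb Z}$ is open in $\mathbb Z_\ell^\times$. Choose an
integer $m\ge1$, prime to $p$, such that $-m$ lies in this closure for every
$x\in\Sigma$. Then there is $c_x\in\sigma_x(\on{Gal}_{k(x)})$ with
\begin{equation}\label{eq:cx}
c_x\,\sigma_x(n,g)\,c_x^{-1}=\sigma_x(-mn,g).
\end{equation}
At an unramified place, any element of $\sigma_x(\on{Gal}_{k(x)})$ will do. We
take $c_{x_0}=1$, and $c_{x_i}=\sigma(\Frob_{x_i})$ for $i=1,2$.

\subsubsection{} Put $K=\Fq(\!(t)\!)$. Fix a large integer $n_0$, and then a
line bundle $L_0$ on $X$ of large degree, trivialized near $\Sigma$. Let
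$L=L_0^m$. We choose
\[
\mathsf P(v)=v^d+a_1v^{d-1}+\dots+a_d,\qquad a_i\in H^0(X,L^i)[\![t]\!],
\]
with the following properties:
\begin{enumerate}
\item Modulo $t$, we have $\mathsf P=\prod_j(v-s_j)$ for distinct non-zero
sections $s_j$ of $L$.
\item At each $x\in\Sigma$, the polynomial $t^{-md}\mathsf P(t^mv)$ agrees with
$\mathsf P_x$ to order $n_0$.
\item Over $K$, the curve $Y_1=\{\mathsf P=0\}$ is smooth, and $a_d$ has simple
zeros.
\end{enumerate}

To find $\mathsf P$, take sections $s_j$ that vanish to order $n_0$ along
$\Sigma$, and let $a_i^0$ be the coefficients of $\prod_j(v-s_j)$. Put
\[
a_i=a_i^0+t^{mi}a_i'+ta_i''.
\]
Here $a'_i$ has the jets prescribed by the $\mathsf P_x$, and
$a_i''\in H^0(L^i(-n_0\Sigma))[\![t]\!]$ is general. Property (3) holds over
$\Sigma$ because $\mathsf P_x$ is Eisenstein. Elsewhere it follows from a
dimension count, since the $a_i''$ separate first order jets.

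\subsubsection{} In the total space of $L\oplus L_0$ over
$X\times\on{Spec}\Fq[\![t]\!]$, consider
\[
\mathcal C=\{(z,w):\ zw=0,\ \ \mathsf P(z+w^m)=0\}.
\]
It is a complete intersection, and it is finite and flat over
$X\times\on{Spec}\Fq[\![t]\!]$. Its dualizing sheaf is the pullback of
$\omega_X\otimes L^d$, which is ample.

The special fiber $C_0$ is generically \'etale over $X$, so it is reduced. It
contains $X=\{z=s_1,\ w=0\}$ as a component.

The generic fiber $C_1$ is the union of $Y_1$ and the smooth curve
$Y_2=\{\mathsf P(w^m)=0\}$. These two curves meet in nodes over the zeros of
$a_d$. Over $x\in\Sigma$ there is a single point, and it is a node with residue
field $K_x=k(x)(\!(t)\!)$. By Krasner's lemma, the two branches at this node
have local fields
\[
K_x(\!(u_x)\!)\quad\text{and}\quad K_x(\!(u_x^{1/m})\!).
\]
For the second branch, note that $v/t^m$ is $u_x$ times a principal unit.

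Both $C_0$ and $C_1$ have a single geometric point over a geometric point of
$\Sigma$, so they are geometrically connected. Thus $\mathcal C$ is admissible.

\subsection{Lifting to characteristic zero}

\subsubsection{} Let $R$ be a Cohen ring of $K$, and let $O$ be its integral
closure in an algebraic closure of $R[1/p]$. The residue field of $O$ is
$\overline K$. Choose $\varphi\in\on{Aut}(\overline K/K)$ that induces
Frobenius on $\overline{\mathbb F}_q$. Lift it to an automorphism $\varphi$ of
$O$ that fixes all the rings $R_n=R[p^{1/\ell^n}]$.

The curve $C_1$ is stable. By \cite{DM}, it has a deformation $\mathcal C'$
over $R$ with smooth generic fiber and with local equation
$\tilde z\tilde w=p$ at each node over $\Sigma$. We take $\tilde z$ and
$\tilde w$ to reduce to $u_x$ and $u_x^{1/m}$ on the two branches.

\begin{prop}\label{p:lift}
On the smooth locus of $\mathcal C'_O$, there is a $\varphi$-equivariant
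$\Gamma$-torsor whose special fiber is the pullback of $\sigma$, and whose
monodromy group on the generic fiber is all of $\Gamma$.
\end{prop}

\begin{proof}
\emph{Step 1.} We treat the finite quotients of $\Gamma$ compatibly, so suppose
that $\Gamma$ is finite. For large $n$, form the twisted curve over $R_n$ that
adjoins $\ell^n$-th roots $z',w'$ of $\tilde z,\tilde w$ at the nodes over
$\Sigma$ \cite{Ols}. Here $z'w'=p^{1/\ell^n}$, and $\mu_{\ell^n}$ acts on $z'$
and $w'$ with weights $1$ and $-1$.

The pullback of $\sigma$ extends to both components of the special fiber of the
twisted curve. On the residual gerbe over $x\in\Sigma$, the two extensions are
given by $(n,g)\mapsto\sigma_x(n,g)$ and $(n,g)\mapsto\sigma_x(-mn,g)$. We glue
them by $c_x$, using \eqref{eq:cx}. At the remaining nodes, we glue by the
identity.

The twisted curve is proper over the complete ring $R_n$. So the resulting
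\'etale torsor lifts uniquely, by Grothendieck's existence theorem. Its base
change to $O$ is $\varphi$-equivariant.

\emph{Step 2.} The total space of the torsor is proper and flat, with
geometrically reduced fibers. So it suffices to show that its geometric special
fiber is connected.

Let $\Gamma^{\on{geo}}$ be the geometric monodromy group of $\sigma$. The map
$Y_1\to X$ is totally ramified at $x_0$, where $\sigma$ is unramified. Hence
the geometric monodromy group on $Y_1$ is still $\Gamma^{\on{geo}}$. Modulo
$\Gamma^{\on{geo}}$, the torsor is pulled back from $\on{Spec}\Fq$ on both
$Y_1$ and $Y_2$. The loop through the nodes over $x_0$ and $x_i$ then has
monodromy $c_{x_i}^{\pm1}$. The elements $c_{x_1}$ and $c_{x_2}$ generate
$\Gamma/\Gamma^{\on{geo}}$, because the degrees of $x_1$ and $x_2$ are coprime.
\end{proof}

\subsection{From sheaves to functions}\label{ss:fun}

\subsubsection{} We can now produce the cusp form.

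\begin{proof}[Proof of Theorem \ref{t:cusp}]
\emph{Step 1.} Suppose that the center of $G$ is a torus. By Proposition
\ref{p:lift} and Theorem \ref{t:GR}, the generic fiber of $\mathcal C'_O$ has a
normalized eigensheaf with a $\varphi$-structure. Apply Theorem \ref{t:spec} to
$\mathcal C'_O$. Then apply it to $\mathcal C$ over the integral closure of
$\Fq[\![t]\!]$ in $\overline K$, taking $U$ to be the smooth locus minus the
preimage of $\Sigma$.

We obtain a normalized Weil eigensheaf for $C_0$. Let $f_0$ be its trace
function. Frobenius has non-zero trace on a one-dimensional complex, so the sum
in Lemma \ref{l:coeff} is non-zero.

Let $F'$ and $\bA'$ be the rings of rational functions and of ad\`eles of the
normalization of $C_0$. We may view $f_0$ as a function on
$G(F')\backslash G(\bA')$ that is right invariant under the compact open
subgroup $\prod_yG(\widehat{\mathcal O}_{C_0,y})$. Up to a positive constant,
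our sum is the Whittaker integral of $f_0$ over $N(F')\backslash N(\bA')$,
evaluated at an ad\`ele that represents $\check\rho(\omega)$.

Now $F$ is a factor of $F'$. Perform this integral in the other factors only.
We get a smooth function $f$ on $G(F)\backslash G(\bA)$ with a non-zero
Whittaker function. At almost all places, $f$ is spherical and is a Hecke
eigenfunction with eigenvalue $\sigma$.

\emph{Step 2.} In general, embed $G$ in a split group $G'$ that has the same
derived group and whose center is a torus. The kernel of
$\check G'\to\check G$ is a central torus. By Tate's theorem, $\sigma$ lifts to
a parameter for $G'$ (see \cite[\S5]{Con}). Apply Step 1 to this lift, and
restrict a suitable right translate of the resulting function to $G(\bA)$. This
gives a function $f$ with the same properties for $G$.

\emph{Step 3.} It remains to show that $f$ is cuspidal, since one of its
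irreducible components is then globally generic. Suppose not. Choose a minimal
parabolic along which $f$ has a non-zero constant term, and let $M$ be its Levi
factor.

That constant term is cuspidal on $M$. It is finite under the spherical Hecke
algebras of $M$, since these are finite over those of $G$. In particular, it is
finite under the center of $M$. So there is a cuspidal representation of $M$
whose Satake parameters map to those of $\sigma$.

Apply \cite{VL} to an unramified twist of this representation, and twist back.
We get a homomorphism $\sigma'$ from the Weil group to $\check M$. By
Chebotarev, the actions of $\sigma$ and $\sigma'$ on $\cg$ have the same
semisimplification. For $\sigma'$, there are at least $\dim Z(\check M)$
trivial constituents. For the irreducible parameter $\sigma$, there are exactly
$\dim Z(\check G)$. This is a contradiction.
\end{proof}

\section{Automorphic realization of Arthur parameters}\label{s:res}

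In this section, $G$ is semisimple and $\psi=(\sigma,\iota)$ is as in Theorem
\ref{t:main}.

\subsection{The cuspidal datum}

\subsubsection{} Let $(e,h,f)$ be the $\mathfrak{sl}_2$-triple of $\iota$. Let
$\check H$ be the connected centralizer of $\sigma$, with graded Lie algebra
$\fh=\bigoplus\fh_i$. Since $\psi$ is discrete, $\check H$ is semisimple and
$e$ is distinguished in $\fh$. So the orbit $\mathbb O=\check H_0\cdot e$ is
open in $\fh_2$, and its stabilizers are finite.

Choose a maximal torus $\check Z$ of $\check H_0$, and let $\check M$ be its
centralizer in $\check G$. Then $\check Z$ is the connected center of
$\check M$, and $\sigma$ is an irreducible parameter for the Levi subgroup $M$.
Let $\tau$ be the globally generic cuspidal representation of $M(\bA)$ given by
Theorem \ref{t:cusp}.

\subsubsection{}\label{s:L} The center of the Zariski closure of
$\sigma(\on{Gal}_F)$ centralizes $\psi$, so it is finite. Hence that closure
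has finite abelianization, and the central character of $\tau$ has finite
order. By \cite{LL}, every subrepresentation $V$ of $\cg$ is pure of weight
zero.

Let $\Sigma$ be a large finite set of places. By \cite{Del}, the partial
$L$-function $L^\Sigma(s,V)$ is holomorphic and non-zero at real
$s>\frac12$, except for a pole of order $\dim V^{\on{Gal}_F}$ at $s=1$. It is
holomorphic at $s=\frac12$, and whether it vanishes there does not depend on
$\Sigma$.

\begin{prop}\label{p:temp}
Every local component $\tau_v$ is tempered.
\end{prop}

\begin{proof}
\emph{Step 1.} Write $\tau_v$ as the Langlands quotient of
$I_Q^M(\delta\otimes\nu)$, where $\delta$ is tempered and generic and $\nu$ is
strictly positive. Let $\fu$ be the nilradical of the dual parabolic. We must
show that $\fu=0$.

Let $\rho$ be the semisimple parameter of $\tau_v$ from \cite{GLa}. It is the
twist by $\nu$ of the parameter of $\delta$. By \cite[Thm.~1.1 and \S3.3]{GHS},
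the parameter of $\delta$ extends to a tempered Weil--Deligne parameter. Let
$n$ be its monodromy operator.

On the other hand, $\rho$ is the semisimplified restriction of the global
parameter of $\tau$ \cite{GLa}. That global parameter acts on
$\check{\mathfrak m}$ with pure weight zero. By \cite[1.8.4]{Del}, $\rho$ has a
monodromy operator $n'$ that makes $\check{\mathfrak m}$ pure of weight zero.

\emph{Step 2.} The monodromy operators for $\rho$ form a vector space, on which
the centralizer of $\rho$ acts. By duality, the orbit of an operator is open
exactly when the corresponding factor $L(s,\check{\mathfrak m})$ is regular at
$s=1$. So the orbit of $n'$ is open.

If the orbit of $n$ is also open, then $n$ and $n'$ are conjugate. In that case
the summand $\fu$ is pure of weight zero for $(\rho,n)$, which forces $\fu=0$.
By the positivity of $\nu$, only the summand $\fu^\vee$ can give a pole at
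$s=1$. So it suffices to show that $L(1,\fu^\vee)$ is finite for $(\rho,n)$.

\emph{Step 3.} The long intertwining operator pulls back the Jacquet integral
for $\overline Q$ to $c(\nu)$ times the Jacquet integral for $Q$. Its image is
the generic representation $\tau_v$, so $c(\nu)\neq0$. Up to a nowhere
vanishing factor, we have
\[
c(\nu)=L(0,\fu)/L(1,\fu^\vee).
\]
Since $L(0,\fu)$ is finite, this finishes the proof.

The displayed formula is the equality of Langlands--Shahidi and Galois
$\gamma$-factors \cite{GLo}, and we recall why it holds. Both sides are
multiplicative, and they agree for principal series. A generic supercuspidal
representation is a component of a generic cuspidal representation whose other
components all lie in principal series \cite[Thm.~1.1]{GLo}. The formula then
follows by comparing the functional equation of local coefficients
(\cite{Sha}, \cite{Lom}) with that of the Galois $L$-function.
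\end{proof}

\subsection{A vanishing in equivariant cohomology}

\subsubsection{} Put
$\mathfrak a^*=X_*(\check Z)\otimes\mathbb R=X^*(M)\otimes\mathbb R$, with the
Killing form $\kappa$ of $\cg$, and put $\lambda_0=h/2\in\mathfrak a^*$. For a
non-zero weight $\alpha$ of $\check Z$, let $\cg^\alpha$ be its weight space.
The Galois invariants in $\cg^\alpha$ have dimension one if $\alpha$ is a root
of $\check H$, and they vanish otherwise.

Let $Q$ be a parabolic subgroup of $G$ with Levi factor $M$. Write
$\alpha>_Q0$ if $\cg^\alpha$ lies in the dual nilradical. We say that $Q$ is
\emph{good} if $\kappa(\lambda_0,y)<0$ for every non-zero $y$ in the closed
chamber $\{y:\alpha(y)\ge0\text{ for all }\alpha>_Q0\}$.

\subsubsection{} Let $\mathcal O$ be the ring of germs of holomorphic functions
on $\mathfrak a^*_{\mathbb C}$ at $\lambda_0$. Let $J\subset\mathcal O$ be the
ideal generated by the homogeneous polynomials of positive degree in
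$\lambda-\lambda_0$ that are invariant under the Weyl group of $\check H_0$. By
Borel's theorem,
\[
\mathcal O/J=H^*(\check Z\backslash\check H_0,\mathbb C).
\]
In particular, $J$ has finite codimension, and it does not contain the product
$\Delta$ of the positive roots of $\check H_0$.

With $\alpha$ running over the roots of $\check H$ such that
$\alpha(\lambda_0)=1$, put
\[
D(\lambda)=\prod_\alpha(\alpha(\lambda)-1),\qquad
D_Q(\lambda)=\prod_{\alpha>_Q0}(\alpha(\lambda)-1).
\]

\begin{lem}\label{l:J}
If $Q$ is not good, then $D_Q\in J$.
\end{lem}

\begin{proof}
Let $V_Q\subset\fh_2$ be the sum of the root spaces with $\alpha<_Q0$. Its
class in $H^*_{\check Z}(\fh_2)$ is $D_Q$. The stabilizer of $e$ is a finite
subgroup of the connected group $\check H_0$, so
$H^*_{\check Z}(\mathbb O,\mathbb C)=\mathcal O/J$. It therefore suffices to
show that $V_Q\cap\mathbb O$ is empty.

Consider the polynomial on $\fh_2$ given by
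\[
\Theta(e')=\prod_{k>0}\det\big(\on{ad}(e')^k:\cg_{-k}\to\cg_k\big)^k.
\]
It does not vanish on $\mathbb O$. Conversely, if $\Theta(e')\neq0$, then
$[\fh_0,e']=\fh_2$, so $e'\in\mathbb O$. For a cocharacter $y$ of $\check Z$,
we have $\Theta(y(t)e')=t^{\kappa(h,y)}\Theta(e')$.

Since $Q$ is not good, its closed chamber contains a cocharacter $y\neq0$ with
$\kappa(h,y)\ge0$. Suppose $e'\in V_Q\cap\mathbb O$. The limit
$e''=\lim_{t\to\infty}y(t)e'$ exists. This forces $\kappa(h,y)=0$ and
$\Theta(e'')\neq0$. So $e''$ lies in $\mathbb O$ and is fixed by $y$, which
contradicts the finiteness of stabilizers.
\end{proof}

\subsection{Putting it together}

\subsubsection{} Let $P_0=M_0N_0$ be the parabolic subgroup dual to
$\bigoplus_{i\geq0}\cg_i$, and choose $P\subset P_0$ with Levi factor $M$. Let
$\phi\in I_P^G(\tau)$ be a factorizable vector that is spherical outside
$\Sigma$. Write $\on{Eis}(\phi,\lambda)$ for its Eisenstein series, and
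$\mathsf M_{Q|P}(\lambda)$ for the global intertwining operators.

\begin{proof}[Proof of Theorem \ref{t:main}]
\emph{Step 1.} We claim that $D(\lambda)\mathsf M_{Q|P}(\lambda)\phi$ is
holomorphic at $\lambda_0$ and divisible by $D_Q$.

Put $Q_0=(Q\cap M_0)N_0$, so that
$\mathsf M_{Q|P}=\mathsf M_{Q|Q_0}\mathsf M_{Q_0|P}$. The second factor is
induced from $M_0$, and $\lambda_0$ is central for $M_0$. Intertwining
operators are holomorphic on the unitary axis \cite[IV.1.11]{MW2}, so this
factor is holomorphic at $\lambda_0$.

By the Gindikin--Karpelevich formula, the first factor is the product of the
local operators at $\Sigma$ with
\begin{equation}\label{eq:GK}
\prod_{\alpha(\lambda_0)>0,\ \alpha<_Q0}
\frac{L^\Sigma(\alpha(\lambda),\cg^\alpha)}{L^\Sigma(1+\alpha(\lambda),\cg^\alpha)}.
\end{equation}
The local operators converge absolutely near $\lambda_0$, by Proposition
\ref{p:temp} and \cite[IV.2.1]{Wal}. Each $\alpha(\lambda_0)$ in \eqref{eq:GK}
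lies in $\frac12\mathbb Z_{>0}$. By \S\ref{s:L}, the product \eqref{eq:GK}
becomes holomorphic after multiplication by $D/D_Q$. This proves the claim.

\emph{Step 2.} The cuspidal constant terms of $\on{Eis}(\phi,\lambda)$ are sums
of Weyl translates of the functions $\mathsf M_{Q|P}(\lambda)\phi$
\cite[II.1.7]{MW2}. So $D\cdot\on{Eis}(\phi,\lambda)$ is holomorphic at
$\lambda_0$.

Let $\partial$ be a linear functional on $\mathcal O/J$. It is a finite
combination of derivatives at $\lambda_0$, so
\[
f_\partial=\partial\big(D\cdot\on{Eis}(\phi,\lambda)\big)
\]
is an automorphic form. By Step 1 and Lemma \ref{l:J}, only the good $Q$
contribute to its cuspidal constant terms. This is exactly Langlands' criterion
for square-integrability \cite[I.4.11]{MW2}. So $f_\partial$ is
square-integrable.

\emph{Step 3.} We show that $f_\partial\ne0$ for suitable $\phi$ and
$\partial$. The constant term of $D\cdot\on{Eis}(\phi,\lambda)$ along
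$M_0\overline N_0$ is a sum of Eisenstein series on $M_0$, each of which is
holomorphic by Step 1. The stabilizer of $\lambda_0$ in the Weyl group is the
Weyl group of $M_0$. So exactly one summand has central exponent $\lambda_0$ at
$\lambda=\lambda_0$, namely
\[
\on{Eis}^{M_0}\big(D(\lambda)\,\mathsf M_{P'|P}(\lambda)\phi,\lambda\big),
\qquad P'=(P\cap M_0)\overline N_0.
\]
It suffices to show that this summand is non-zero modulo $J$.

We take its Whittaker coefficient on $M_0$. By the Casselman--Shalika formula
(see \cite{Sha}), this coefficient is a product of three factors.
\begin{itemize}
\item The first is $D(\lambda)$ times \eqref{eq:GK} for $Q=P'$. It is a unit in
$\mathcal O$, by \S\ref{s:L} and the hypothesis $L(\frac12,\cg_1)\ne0$.
\item The second is the product of $L^\Sigma(1+\alpha(\lambda),\cg^\alpha)^{-1}$
over the $\alpha>_P0$ with $\alpha(\lambda_0)=0$. By \S\ref{s:L}, it is
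$\Delta$ times a unit.
\item The third is the product over $v\in\Sigma$ of the Jacquet integrals for
$M_0$, applied to the vectors
$\int_{\overline N_0(F_v)}\phi_v\in I^{M_0}_{P\cap M_0}(\tau_v)$. These Jacquet
integrals are holomorphic and non-zero functionals. If $\phi_v$ is supported in
the open cell $P_0\overline N_0$, the vector can be prescribed arbitrarily at
$\lambda_0$. So we can make this factor a unit.
\end{itemize}
The coefficient is therefore $\Delta$ times a unit, and it does not lie in $J$.

\emph{Step 4.} Outside $\Sigma$, the form $f_\partial$ is a generalized
eigenvector of the spherical Hecke algebras, with Satake parameters
$\sigma(\Frob_v)q_v^{-\lambda_0}$. Conjugation by the Weyl element of $SL_2$
replaces $-\lambda_0$ by $\lambda_0$. A non-zero square-integrable automorphic
form generates a finite direct sum of irreducible subrepresentations of
$L^2(G(F)\backslash G(\bA))$. Any one of these has the required Satake
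parameters.
\end{proof}

\end{document}
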